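\documentclass[a4paper,10pt]{scrartcl}

\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem*{MainThm}{Theorem}

\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}

\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Exa}[Thm]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\cW}{\mathcal{W}}
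\newcommand{\cM}{\mathcal{M}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\gs}{\mathfrak{g}^*_{\mathrm s}}

\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Prim}{Prim}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tr}{tr}

\title{Bicontinuity of the quantization of coadjoint orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\maketitle

\begin{abstract}
\noindent{\bf Abstract.} For an arbitrary finite dimensional complex Lie algebra, we prove that the coadjoint orbits with a solvable polarization embed homeomorphically, through the Duflo map, into the primitive spectrum of the enveloping algebra. We also show that the whole primitive spectrum retracts continuously onto them, with finite fibres. The solvable case is Mathieu's bicontinuity theorem, of which we get a new proof. Geometric rules for induction, restriction and tensor products follow.
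\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

Alekseev and Lachowska \cite{AL} quantize a semi-simple coadjoint orbit with the help of a generalized Verma module. Calaque and N\"af \cite{CN} found that the characteristic class of the resulting $\star$-product differs from the symplectic class by the half-sum of positive roots. To quantize a prescribed orbit, one should therefore twist the Verma module by half-densities.

In this form the recipe makes sense for any finite dimensional complex Lie algebra $\g$. Let $\gs\subset\g^*$ be the set of linear forms that have a solvable polarization; it contains all regular forms. Inducing $f\in\gs$ from such a polarization, with the half-density twist, gives a module whose annihilator $I(f)$ is a primitive ideal. This defines the {\it Duflo map}
$$
I:\gs/G\longrightarrow\Prim U(\g)\,,
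$$
where $G$ is the algebraic adjoint group. The orbit method predicts that quantized orbits degenerate exactly as classical ones do, that is, that $I$ is bicontinuous.

\medskip

For solvable $\g$ one has $\gs=\g^*$, and $I$ is the Dixmier map. It is continuous by Conze--Duflo \cite{CD} and bijective (see \cite{Re} and \cite[Chapter 6]{Dix}). The continuity of its inverse was proved by Conze \cite{Co75} for nilpotent $\g$, and by Mathieu \cite{Ma} for solvable $\g$. For reductive $\g$ the inverse of $I$ is the infinitesimal character; the non-regular orbits are studied in \cite{BJ,Lo}. For general $\g$, Duflo \cite{Du71,Du82} and Moeglin--Rentschler \cite{MR} classified the primitive ideals, but as a set. To our knowledge bicontinuity was not known beyond the solvable and reductive cases. We prove it in general, in a form that involves all primitive ideals.

\begin{MainThm}
For every finite dimensional complex Lie algebra $\g$, the Duflo map is a homeomorphism onto its image. It has a continuous left inverse $\pi:\Prim U(\g)\to\gs/G$, with finite fibres, such that for every subset $\Sigma\subset\gs$ and every primitive ideal $P$
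$$
\bigcap_{f\in\Sigma}I(f)\subset P\quad\Longleftrightarrow\quad\pi(P)\subset\overline{G\cdot\Sigma}\,.
$$
\end{MainThm}

Thus $\pi$ is an infinitesimal character for arbitrary Lie algebras. As a map of sets it is implicit in \cite{Du82,MR}. The main new point is the implication from left to right, and its proof does not use \cite{Ma}.

\medskip

The difficulty is that an inclusion of annihilators says little about the modules themselves. This changes after reduction modulo a large prime, because the enveloping algebra becomes finite over its center. As Grassmannians are projective, a simple module that is killed by the annihilator of a closed family of induced modules is then a subquotient of a single member of the family. Subquotients, in turn, can be followed through Mackey's induction. Reduction modulo $p$ has served for other questions on enveloping algebras, for instance in \cite{Pr}.

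\subsubsection*{Organization of the paper}

Section 1 collects standard material on induced ideals. Section 2 sets up Mackey's induction and proves the continuity of $I$; the ideas there go back to \cite{CD,Du71,Du82}. The heart of the paper is Section 3, which takes place in characteristic $p$. In Section 4 we put the two halves together and derive the rules for induction, restriction and tensor products.

\subsubsection*{Notation}

We write $\fn$ for the largest nilpotent ideal of $\g$, and $G$ for the smallest algebraic subgroup of $\Aut(\g)$ containing all the $\exp(\ad X)$. It preserves every ideal of $U(\g)$ \cite[2.4.17]{Dix}. Ideals are two-sided unless stated otherwise. A closed subset of $\g^*$ is {\it invariant} if it is $G$-stable, or equivalently stable under the $\exp(\ad X)$. The topologies are those of Zariski and Jacobson. If $\lambda$ is a linear form on a subspace $\h\subset\g$, then $\lambda+\h^\perp\subset\g^*$ is the set of its extensions.


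\section{Short recollection on induced ideals}

For a subalgebra $\fk\subset\g$ let $\theta_{\g/\fk}(X)=\frac12\tr(\ad X\,|\,\g/\fk)$, $X\in\fk$. The {\it twisted induction} of a $\fk$-module $V$ is
$$
\ind_\fk^\g V=U(\g)\otimes_{U(\fk)}\big(V\otimes\C_{\theta_{\g/\fk}}\big)\,.
$$
It is exact and transitive. Its annihilator is the largest ideal contained in $U(\g)\Ann(V\otimes\C_{\theta_{\g/\fk}})$ \cite[5.1.7]{Dix}, and is denoted $\ind_\fk^\g(\Ann V)$. This operation on ideals preserves inclusions and intersections.

\subsection{Pairs and polarizations}

\begin{Def}
A {\it pair} $(\h,\lambda)$ consists of a solvable subalgebra $\h\subset\g$ and a character $\lambda$ of $\h$. We set $M(\h,\lambda)=\ind_\h^\g\C_\lambda$, and denote its generator by $1$. For a set $\Omega$ of pairs we define
$$
J(\Omega)=\bigcap_{(\h,\lambda)\in\Omega}\Ann M(\h,\lambda)\qquad\textrm{and}\qquad
Z(\Omega)=\overline{\bigcup_{(\h,\lambda)\in\Omega}G\cdot(\lambda+\h^\perp)}\,.
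$$
\end{Def}

Let $\Gr$ be the disjoint union of the Grassmannians of $\g$. Pairs form a closed subvariety of the dual of the tautological bundle on $\Gr$. Above a standard affine chart of $\Gr$ the modules $M(\h,\lambda)$ share a PBW basis, in which the matrix coefficients of any $u\in U(\g)$ are regular functions of $(\h,\lambda)$.

\begin{Lem}\label{lem-closure}
Let $\overline\Omega$ be the closure of $G\cdot\Omega$. Then $J(\Omega)=J(\overline\Omega)$, and this is the set of $u$ such that $u\cdot1=0$ in $M(\h,\lambda)$ for all $(\h,\lambda)\in\overline\Omega$. Moreover $Z(\Omega)$ is the union of the $\lambda+\h^\perp$ for $(\h,\lambda)\in\overline\Omega$.
\end{Lem}
\begin{proof}
The pairs whose module is killed by a given element form a closed $G$-stable set, so $J(\Omega)=J(\overline\Omega)$. The elements that kill all the generators form a $G$-stable left ideal. This is an ideal, so it kills the modules.

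The map $(\h,\xi)\mapsto(\h,\xi_{|\h})$ from $\Gr\times\g^*$ to the dual tautological bundle is open. Hence the preimage of $\overline\Omega$ is the closure of the preimage of $G\cdot\Omega$. The last claim follows because the projection $\Gr\times\g^*\to\g^*$ is closed.
\end{proof}

A subalgebra is {\it subordinate} to $f\in\g^*$ if it is isotropic for $f([\cdot,\cdot])$. It is a {\it polarization} of $f$ if it is maximal among isotropic subspaces. If $\fp$ is a solvable polarization, the stabilizer of $f+\fp^\perp$ in $G$ has a dense orbit through $f$ in this affine space, because $\fp\cdot f=\fp^\perp$. Therefore
\begin{equation}\label{eq-pol}
Z(\fp,f)=\overline{G\cdot f}\,.
\end{equation}

\begin{Exa}[Reductive Lie algebras]\label{exa-red}
Let $\g$ be reductive, with Borel subalgebra $\fb=\ft\oplus\fn_+$ and Weyl group $W$. We view $\nu\in\ft^*$ as a character of $\fb$. The following facts will be used.
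\begin{itemize}
\item Each fibre of the quotient map $\chi:\g^*\to\ft^*/W$ contains exactly one regular orbit. The space $\nu+\fb^\perp$ lies in the fibre over $\chi(\nu)$ and meets that orbit \cite{Ko}.
\item The Harish-Chandra isomorphism $\gamma$, from the center of $U(\g)$ to $S(\ft)^W$, is such that a central element $\zeta$ acts on the Verma module $M(\fb,\nu)$ by $\gamma(\zeta)(\nu)$.
\item The ideal $J(\fb,\nu)$ is primitive, is generated by its central elements, and is contained in only finitely many primitive ideals \cite[8.4.3, 8.4.4, 8.5.7]{Dix}.
\end{itemize}
A polarization of $f$ has dimension at least $\dim\fb$, with equality exactly when $f$ is regular. So $\gs$ is the regular set and solvable polarizations are Borel subalgebras. For any such polarization $\fp$ of $f$, the ideal $J(\fp,f)$ is the minimal primitive ideal with infinitesimal character $\chi(f)$.
\end{Exa}

\subsection{Two finiteness properties}

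Every semiprime ideal of $U(\g)$ is an intersection of primitive ones \cite[3.1.15]{Dix}. Primitive ideals are characterized as follows.

\begin{Thm}[Dixmier--Moeglin, \cite{Mo}]\label{thm-DM}
A prime ideal $P\subset U(\g)$ is primitive if and only if the intersection of the prime ideals strictly containing $P$ is different from $P$.
\end{Thm}

We also need Grothendieck's generic freeness \cite[Theorem 14.4]{Ei}. Let $\Lambda$ be a Noetherian domain. If a graded module is finitely generated over a polynomial ring over $\Lambda$, then all its components become free after inverting one non-zero element of $\Lambda$. The next Lemma transposes an argument of Hochster and Roberts \cite{HR}.

\begin{Lem}\label{lem-free}
Let $R$ be the enveloping algebra of a Lie algebra which is free of finite rank over $\Lambda$. Let $M$ be a finitely generated $R[x_1,\dots,x_n]$-module and $N\subset M$ a finitely generated $R$-submodule. Then $M/N$ becomes $\Lambda$-free after inverting a non-zero element of $\Lambda$.
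\end{Lem}
\begin{proof}
For a finitely generated module over $R_j=R[x_1,\dots,x_j]$, generic freeness follows by passing to the associated graded of a good filtration.

Choose a finitely generated $R$-submodule $M_0\supset N$ that generates $M$, and put $M_j=R_jM_0$. Filter $M_j$ by the submodules $\sum_{i\leq k}x_j^iM_{j-1}$. The successive quotients are finitely generated over $R_{j-1}$, and $x_j$ maps each of them onto the next. By Noetherianity they fall into finitely many isomorphism classes. It suffices to make these modules and $M_0/N$ free.
\end{proof}


\section{Mackey induction after Conze--Duflo and Duflo}

\subsection{Elementary moves}\label{ssec-moves}

Let $\fa\subset\fn$ be an abelian subalgebra and $\ell\in\fa^*$. A pair $(\h,\lambda)$ is {\it compatible} with $(\fa,\ell)$ if $\h$ normalizes $\fa$ and $\lambda=\ell$ on $\fa\cap\h$. It is {\it adapted} if in addition $\fa\subset\h$.

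Suppose that $(\h,\lambda)$ is compatible but not adapted. By Lie's theorem there is $X\in\fa\setminus\h$ with $[\h,X]\subset(\fa\cap\h)+\C X$. Put $\fk=\h\oplus\C X$, and let $\xi\in\fk^*$ be the extension of $\lambda$ with $\xi(X)=\ell(X)$. For $Y\in\h$, let $\alpha(Y)$ be the eigenvalue of $\ad Y$ on $\fk/\h$ and let $\beta(Y)=\xi([Y,X])$. We extend $\alpha$ to a character of $\fk$ by $\alpha(X)=0$. Then $\ind_\h^\fk\C_\lambda=\C[x]$, where $x=X-\ell(X)$, and $Y\in\h$ acts by
\begin{equation}\label{eq-op}
\big(\alpha(Y)x+\beta(Y)\big)\partial_x+\lambda(Y)+\tfrac12\alpha(Y)\,.
\end{equation}

\begin{Def}
An {\it elementary move} replaces $(\h,\lambda)$ with the following pair $(\h',\lambda')$.
\begin{itemize}
\item If $\beta\neq0$, then $\h'=\ker\beta\oplus\C X$ and $\lambda'=\xi_{|\h'}$.
\item If $\beta=0$, then $\h'=\fk$ and $\lambda'=\xi+s\alpha$, for an arbitrary scalar $s$.
\end{itemize}
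\end{Def}

The new pair is again compatible, and $\fa\cap\h'=(\fa\cap\h)\oplus\C X$. So finitely many moves lead to an adapted pair. When $\beta\neq0$, the commutator of two operators \eqref{eq-op} shows that
\begin{equation}\label{eq-shift}
\theta_{\fk/\h'}(Y)=-\tfrac12\alpha(Y)\qquad(Y\in\ker\beta)\,.
\end{equation}

\begin{Lem}\label{lem-move}
Let $(\h',\lambda')$ be obtained from $(\h,\lambda)$ by an elementary move.
\begin{enumerate}[(i)]
\item An invariant closed set that contains $\lambda+\h^\perp$ also contains $\lambda'+\h'^\perp$.
\item $J(\h,\lambda)\subset J(\h',\lambda')$, with equality if $\beta\neq0$.
\end{enumerate}
\end{Lem}
\begin{proof}
(i) Consider the forms on $\fk$ all of whose extensions lie in the given set. They make up a closed set which is stable under $\exp(t\ad X)$ and contains every extension of $\lambda$. As $(\ad X)^2=0$ on $\fk$, it contains for all $t,\varepsilon\in\C$ the form
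$$
X\mapsto\ell(X)+\varepsilon\,,\qquad Y\mapsto\lambda(Y)+t\big(\beta(Y)+\varepsilon\alpha(Y)\big)\quad(Y\in\h)\,.
$$
If $\beta\neq0$, taking $\varepsilon=0$ gives all extensions of $\lambda'$ to $\fk$. If $\beta=0$, take $t=s/\varepsilon$ and let $\varepsilon$ tend to $0$.

(ii) By transitivity it suffices to compare annihilators in $U(\fk)$. If $\beta=0$, then $\fk$ acts on $x^j\C[x]/x^{j+1}\C[x]$ by the character $\xi+(j+\frac12)\alpha$. These characters are dense in the line $\xi+\C\alpha$, and the claim follows.

If $\beta\neq0$, then \eqref{eq-op} defines a surjection from $U(\fk)$ onto the Weyl algebra $A_1$, which is simple. Hence $\C[x]$ and $A_1/A_1x$ have the same annihilator. By \eqref{eq-shift}, $\h'$ acts on the generator of $A_1/A_1x$ by $\lambda'+\theta_{\fk/\h'}$. The resulting map $\ind_{\h'}^\fk\C_{\lambda'}\to A_1/A_1x$ is bijective, since for $\beta(Y)\neq0$ the vectors $Y^j\cdot1$ form a basis on both sides.
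\end{proof}

\subsection{Abelian ideals}\label{ssec-ab}

Let $\fa$ be an abelian ideal of $\g$ and $\ell\in\fa^*$. Set
$$
\g_1=\{Y\in\g\,|\,\ell([Y,\fa])=0\}\,,\qquad\bar\g=\g_1/\ker\ell\,.
$$
The image of $\fa$ is central in $\bar\g$. A form $f\in\g^*$ extending $\ell$ induces a form $\bar f$ on $\bar\g$. We regard $\bar\g$-modules as $\g_1$-modules and write $\ind$ for $\ind_{\g_1}^\g$.

An adapted pair $(\h,\lambda)$ has $\h\subset\g_1$. Dividing by $\ker\ell$ gives a bijection onto the adapted pairs $(\bar\h,\bar\lambda)$ of $\bar\g$, and
\begin{equation}\label{eq-ab}
M(\h,\lambda)=\ind M(\bar\h,\bar\lambda)\,.
\end{equation}
Since $\g_1$ is the orthogonal of $\fa$ for $f([\cdot,\cdot])$, the subalgebra $\h$ is a polarization of $f$ if and only if $\bar\h$ is a polarization of $\bar f$.

The next Lemma holds over any field. Its first part is Blattner's classical criterion.

\begin{Lem}\label{lem-filt}
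Let $V$ be a $\g_1$-module on which $\fa$ acts by $\ell$, and let $M=U(\g)\otimes_{U(\g_1)}V$.
\begin{enumerate}[(i)]
\item In characteristic $0$, every non-zero submodule of $M$ meets $V$. In particular $M$ is simple if $V$ is.
\item In characteristic $p$, let $L$ be a subquotient of $M$ and let $L_1\subset L$ be a simple $\g_1$-submodule on which $\fa$ acts by $\ell$. Then $L_1$ is a subquotient of $V$.
\end{enumerate}
\end{Lem}
\begin{proof}
Choose a basis $Y_1,\dots,Y_d$ of a complement of $\g_1$, and $X_i\in\fa$ with $\ell([X_i,Y_j])=\delta_{ij}$. The filtration of $M$ by the subspaces $U_k(\g)V$ is $\g_1$-stable, and $\gr M=S(\g/\g_1)\otimes V$ as a $\g_1$-module. The element $X_i-\ell(X_i)$ lowers the filtration by one and induces $\partial_i=\partial/\partial Y_i$. This gives (i).

For (ii) write $L=M'/M''$ and use the induced filtrations, so that $\gr L=\gr M'/\g\mathfrak r M''$ is the quotient of $\gr M'$ by $\gr M''$. Being simple, $L_1$ embeds into one component of $\gr L$, and its image is killed by all the $\partial_i$. The subspaces $\gr M'$ and $\gr M''$ are stable under the $Y_i$ and the $\partial_i$, hence under
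$$
\prod_{i=1}^d\ \sum_{k=0}^{p-1}\frac{(-Y_i)^k\partial_i^k}{k!}\,.
$$
Because $\partial_i^p=0$, this operator is a projector onto the common kernel of the $\partial_i$. So the common kernel in $\gr M'$ maps onto the common kernel in $\gr L$. The former is a $\g_1$-submodule of the space of polynomials in $Y_1^p,\dots,Y_d^p$ with coefficients in $V$. Derivations kill $p$-th powers, so this space is a direct sum of copies of $V$.
\end{proof}

The following fact belongs to the theory of \cite{Du82,MR}. We give a proof that does not require $\g$ to be algebraic.

\begin{Lem}\label{lem-mackey}
Let $\fa$ be an abelian ideal and $P\in\Prim U(\g)$. There exist $\ell\in\fa^*$ and a primitive ideal $\bar P\subset U(\bar\g)$, containing $X-\ell(X)$ for all $X\in\fa$, such that $P=\ind\bar P$.
\end{Lem}
\begin{proof}
Write $U=U(\g)$. Let $P'\supsetneq P$ be the intersection of the prime ideals strictly containing $P$. The ideal $P\cap S(\fa)$ is prime \cite[3.3.4]{Dix}; let $B\subset\fa^*$ be its zero set. For $\ell\in B$ let $I_\ell\subset S(\fa)$ be the corresponding maximal ideal and let $N_\ell=U/(P+UI_\ell)$.

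The $\g_1$-submodule of $N_\ell$ generated by $1$ can be written $V\otimes\C_{\theta_{\g/\g_1}}$, where $\fa$ acts on $V$ by $\ell$. By Lemma \ref{lem-filt}(i), $N_\ell=\ind V$. Thus for every primitive ideal $\bar P\supset\Ann V$, the ideal $\ind\bar P$ is primitive and contains $P$.

Suppose that none of these ideals equals $P$, for any $\ell$. Then they all contain $P'$. The intersection of the $\bar P$ acts nilpotently on $V$, so a power of $P'$ kills $N_\ell$. Since $B$ is irreducible and $\C$ is uncountable, there is an $n$ such that $P'^n\subset P+UI_\ell$ for a dense set of $\ell\in B$.

Filter $U/P$ by the images of the $U_k(\g)S(\fa)$. The associated graded is a finitely generated commutative $\C[B]$-algebra. Hence the right $\C[B]$-module $U/P$ becomes free after inverting some $d\in S(\fa)\setminus P$. The image of $P'^n$ in this free module vanishes on a dense set, so it is zero. As $P'^n$ is a finitely generated left ideal, $P'^nd^m\subset P$ for some $m$. This is impossible, because $P$ is prime and contains neither $P'^n$ nor $d^m$.
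\end{proof}

\subsection{Heisenberg ideals}\label{ssec-heis}

Suppose that $\fn$ is a Heisenberg algebra of dimension at least $3$, whose center $\C z$ is central in $\g$. Let $\ell\in\fn^*$ be such that $c=\ell(z)\neq0$. The space $N=\ker\ell$ is symplectic for $\ell([\cdot,\cdot])$, and
$$
\g=\g_1\oplus N\,,\qquad\textrm{where}\quad\g_1=\{Y\in\g\,|\,\ell([Y,\fn])=0\}\,.
$$
The subalgebra $\g_1$ acts on $N$ preserving the form. Forms $f\in\g^*$ extending $\ell$ correspond to forms $f_1\in\g_1^*$ with $f_1(z)=c$.

Let $\cW=U(\fn)/(z-c)$ be the Weyl algebra of $N$. For $Y\in\g_1$, let $\mu(Y)\in\cW$ be the symmetrized quadratic element with $[\mu(Y),X]=[Y,X]$ for all $X\in N$. Sending $Y$ to $\mu(Y)\otimes1+1\otimes Y$ gives the usual isomorphism
\begin{equation}\label{eq-weyl}
U(\g)/(z-c)\cong\cW\otimes U(\g_1)/(z-c)\,.
\end{equation}
As $\cW$ is central simple, every ideal of $U(\g)$ containing $z-c$ has the form $\cW\otimes P_1$. By Theorem \ref{thm-DM} it is primitive exactly when $P_1$ is.

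By Lie's theorem, every solvable subalgebra of $\g$ normalizes some $\fa=\C z\oplus N'$ with $N'\subset N$ Lagrangian. Let $(\h,\lambda)$ be adapted to $(\fa,\ell_{|\fa})$. If $Y_1+X\in\h$ with $Y_1\in\g_1$ and $X\in N$, then $\ell([X,\fa])=0$, so $X\in N'$. Hence $\h=\h_1\oplus N'$ with $\h_1=\h\cap\g_1$.

For $Y\in\h_1$ one has $\mu(Y)\equiv\frac12\tr(\ad Y\,|\,N/N')$ modulo $\cW N'$. Comparing defining left ideals under \eqref{eq-weyl}, we get
\begin{equation}\label{eq-heis}
M(\h,\lambda)\cong\cW/\cW N'\otimes M(\h_1,\lambda_{|\h_1})\,.
\end{equation}
The spaces $\g_1$ and $N$ are orthogonal for $f([\cdot,\cdot])$. So $\h$ is a polarization of $f$ if and only if $\h_1$ is a polarization of $f_1$. Every solvable polarization of $f_1$ arises in this way, since it normalizes some $N'$. Formul\ae\ \eqref{eq-weyl} and \eqref{eq-heis} remain valid in odd characteristic.

\subsection{The reductive case}

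We use the notation of Example \ref{exa-red}.

\begin{Lem}\label{lem-red}
Let $\g$ be reductive and $(\h,\lambda)$ a pair with $\h\subset\fb$. Let $Z_\fb\subset\fb^*$ be the set $Z(\h,\lambda)$ formed in the Lie algebra $\fb$. There is an affine subspace $A\subset\ft^*$ such that:
\begin{enumerate}[(i)]
\item $A\subset Z_\fb$.
\item A central element $\zeta\in U(\g)$ with $\gamma(\zeta)_{|A}=0$ kills $M(\h,\lambda)$.
\item $\chi(\lambda+\h^\perp)\subset\chi(A)$.
\end{enumerate}
\end{Lem}
\begin{proof}
Let $\Delta_0$ be the set of simple roots $\alpha$ whose root vector $e_\alpha$ does not vanish identically on $Z_\fb$. Let $\fq=\fm\oplus\fu$ be the standard parabolic subalgebra whose Levi factor $\fm$ has simple roots $\Delta_0$, and let $\fz$ be the center of $\fm$. The elements of $\fb$ that vanish on $Z_\fb$ form an ideal of $\fb$, contained in $\ker\lambda\subset\h$. This ideal contains $\fu$. We define
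$$
A=\{\nu\in\ft^*\,|\,\nu=\lambda\textrm{ on }\fz\cap\h\}\,.
$$

(i) Since $[\fb,\fz]\subset\fu$, the restriction map $Z_\fb\to\fz^*$ is constant on orbits. Its image is therefore $A_{|\fz}$. The set $Z_\fb$ is irreducible, so the $\xi\in Z_\fb$ with $\xi(e_\alpha)\neq0$ for all $\alpha\in\Delta_0$ form a dense subset. Fix such a $\xi$.

The map $n\mapsto(n\cdot\xi)_{|\ft}$ sends the group $\exp(\fn_+)$ to $\xi_{|\ft}+\fz^\perp$. Its differential at the identity sends $e_\alpha$ to $\xi(e_\alpha)\alpha$, and $\Delta_0$ spans $\fz^\perp$. Hence this map is dominant. Contracting with a one-parameter subgroup of the torus shows that $\eta_{|\ft}\in Z_\fb$ for all $\eta\in Z_\fb$. Thus $\xi_{|\ft}+\fz^\perp\subset Z_\fb$. The union of these affine spaces is dense in $A$.

(ii) We have $M(\h,\lambda)=\ind_\fq^\g V$ with $V=\ind_\h^\fq\C_\lambda$. The ideal $\fu$ kills $V$, and $\fz\cap\h$ acts on $V$ by $\lambda$. The element $\zeta$ acts on $M(\h,\lambda)$ through the central element of $U(\fm)$ whose Harish-Chandra image is $\gamma(\zeta)$. Suppose that $\gamma(\zeta)$ vanishes on $A$. Averaging over the Weyl group $W_\fm$ shows that it lies in the ideal of $S(\ft)^{W_\fm}$ generated by the $H-\lambda(H)$, $H\in\fz\cap\h$. So $\zeta$ acts by zero.

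(iii) A form $f\in\lambda+\h^\perp$ vanishes on $\fu$, so an invariant polynomial takes the same value at $f$ and at $f_{|\fm}$. If this polynomial vanishes on $A$, then as in (ii) its restriction to $\fm^*$ lies in the ideal generated by the $H-\lambda(H)$. It therefore vanishes at $f$. Finally $\chi(A)$ is closed, because $\ft^*\to\ft^*/W$ is finite.
\end{proof}

\subsection{Continuity of the Duflo map}

\begin{Lem}\label{lem-cases}
Every Lie algebra $\g$ satisfies one of the following:
\begin{enumerate}[(a)]
\item It has an abelian ideal $\fa$ such that $\dim\bar\g<\dim\g$ for all $\ell\in\fa^*$.
\item $\fn$ is a Heisenberg algebra of dimension at least $3$, whose center $\C z$ is central in $\g$.
\item It is reductive.
\end{enumerate}
\end{Lem}
\begin{proof}
Any non-zero abelian ideal other than a central line gives (a). Assume that there is none.

If $\fn$ is abelian, it is central. The radical $\mathfrak r$ satisfies $[\g,\mathfrak r]\subset\fn$, so it is nilpotent and equals $\fn$. Thus $\g$ is reductive.

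Otherwise the center of $\fn$ is a central line $\C z$. The intersection of $[\fn,\fn]+\C z$ with the second center of $\fn$ is an abelian ideal of $\g$, hence equals $\C z$. A non-zero ideal of the nilpotent algebra $\fn/\C z$ meets its center. So $[\fn,\fn]\subset\C z$, which gives (b).
\end{proof}

In case (b) we use \S\ref{ssec-ab} with $\fa=\C z$ and $\ell=0$ when $z$ acts by $0$, and \S\ref{ssec-heis} when it acts by a non-zero scalar. Thus, unless $\g$ is reductive, we can always pass to a Lie algebra $\bar\g$ or $\g_1$ of smaller dimension.

\begin{Prop}\label{prop-cont}
Let $f\in\gs$.
\begin{enumerate}[(i)]
\item The ideal $I(f):=J(\fp,f)$ is primitive and independent of the solvable polarization $\fp$.
\item If $f\in Z(\Omega)$, then $J(\Omega)\subset I(f)$.
\end{enumerate}
In the setting of \S\ref{ssec-ab}, a form $f$ extending $\ell$ has a solvable polarization if and only if $\bar f$ has one, and then $I(f)=\ind I(\bar f)$. In the setting of \S\ref{ssec-heis} the same holds for $f_1$, with $I(f)=\cW\otimes I(f_1)$.
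\end{Prop}
\begin{proof}
We argue by induction on $\dim\g$. By Lemma \ref{lem-closure}, (ii) amounts to the inclusion $J(\h,f)\subset I(f)$ for every solvable $\h$ subordinate to $f$.

In the setting of \S\ref{ssec-ab} or \S\ref{ssec-heis}, apply elementary moves to $(\h,f_{|\h})$, always choosing $s=0$. We obtain an adapted $\h'$, subordinate to $f$, with $J(\h,f)\subset J(\h',f)$. If $\h$ is a polarization, then no move has $\beta=0$, since it would produce a larger subordinate subalgebra. In that case $\h'$ is a polarization and $J(\h,f)=J(\h',f)$. Now \eqref{eq-ab} and \eqref{eq-heis} reduce all the assertions to those for $\bar f$ or $f_1$. Primitivity passes to $\g$ by Lemma \ref{lem-filt}(i) or by \eqref{eq-weyl}.

By Lemma \ref{lem-cases} it remains to treat reductive $\g$. Here (i) is Example \ref{exa-red}, and (ii) is clear if $\g$ is abelian. Otherwise we may assume that $\h\subset\fb$. By Lemma \ref{lem-red} there is $\nu\in\ft^*\cap Z_\fb$ with $\chi(\nu)=\chi(f)$. The induction hypothesis for $\fb$ shows that the annihilator of $\ind_\h^\fb\C_f$ kills $\C_\nu$. Inducing to $\g$ gives $J(\h,f)\subset J(\fb,\nu)=I(f)$.
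\end{proof}

The center of $\g$ lies in every polarization. So $I(f)$ contains $X-f(X)$ for every central $X\in\g$.


\section{The parameter of a primitive ideal}

\subsection{Reduction modulo $p$}

Finitely many Lie algebras, subspaces, linear forms, closed sets and ideals are defined over a finitely generated subring $\Lambda\subset\C$. A {\it reduction} is a ring homomorphism from $\Lambda$ to an algebraic closure $F$ of some $\mathbb F_p$. Every such $\Lambda$ has reductions.

A reduction gives objects $\g_F$, $Z_F$, $P_F$ and so on. Here $Z_F$ is defined by the reductions of fixed equations of $Z$, and $P_F$ is the ideal generated by the reductions of fixed generators of $P$. A property holds {\it for almost all reductions} if it holds for all reductions of a suitable finitely generated $\Lambda$. Finitely many such properties hold simultaneously, and we may always assume that $p>\max(2,\dim\g)$. Pairs of $\g_F$ and their modules are defined as over $\C$.

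We use three standard facts.
\begin{itemize}
\item {\it Transfer.} A first-order statement in the language of rings, with finitely many complex parameters, that is true over $\C$ is true over $F$ for almost all reductions. This follows from quantifier elimination for algebraically closed fields. It applies to statements about all pairs, since these are described by boundedly many coordinates.
\item The center $\cZ$ of $U(\g_F)$ is a finitely generated algebra, and $U(\g_F)$ is a finite $\cZ$-module \cite{Za}. So simple modules are finite dimensional, and $\cZ$ acts on them by scalars. For $X\in\fn_F$ we have $(\ad X)^p=0$, hence $X^p\in\cZ$.
\item Let $L$ be a simple subquotient of a finitely generated $U(\g_F)$-module $M$, and let $\fc\subset\cZ$ be an ideal that kills $L$. Then $L$ is a subquotient of $M/\fc M$. Indeed, by the Artin--Rees lemma it is a subquotient of some $M/\fc^nM$, and each $\fc^iM/\fc^{i+1}M$ is a quotient of a sum of copies of $M/\fc M$.
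\end{itemize}

\begin{Def}
Let $Z\subset\g^*$ be an invariant closed set. A simple $\g_F$-module {\it lies over $Z$} if it is a subquotient of $M(\h,\lambda)$ for some pair of $\g_F$ with $\lambda+\h^\perp\subset Z_F$.
\end{Def}

\begin{Lem}\label{lem-movep}
Fix $Z$. The following holds for almost all reductions. Let $L$ be a simple subquotient of $M(\h,\lambda)$, where $\lambda+\h^\perp\subset Z_F$. Let $\fa\subset\fn_F$ be an abelian subalgebra normalized by $\h$, and let $\ell\in\fa^*$ be such that $(X-\ell(X))^p$ kills $L$ for all $X\in\fa$. Then $L$ is a subquotient of $M(\h',\lambda')$ for a pair adapted to $(\fa,\ell)$, with $\lambda'+\h'^\perp\subset Z_F$.
\end{Lem}
\begin{proof}
For $X\in\fa\cap\h$, the central element $(X-\lambda(X))^p$ kills $M(\h,\lambda)$, so $\lambda(X)=\ell(X)$. Thus the pair is compatible. By transfer, elementary moves exist over $F$ and satisfy Lemma \ref{lem-move}(i). It is therefore enough to find one move such that $L$ is a subquotient of the new module.

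We use the notation of \S\ref{ssec-moves}. The element $x^p$ is central and kills $L$. So $L$ is a subquotient of
$$
M(\h,\lambda)/x^pM(\h,\lambda)=\ind_\fk^{\g_F}\big(F[x]/(x^p)\big)\,,
$$
where $\fk$ acts by \eqref{eq-op}.

If $\beta=0$, the composition factors of $F[x]/(x^p)$ are the characters $\xi+(j+\frac12)\alpha$. Then $L$ is a subquotient of the module induced from one of them.

If $\beta\neq0$, then $F[x]/(x^p)$ is generated by $x^{p-1}$. On this vector $X$ acts by $\ell(X)$, and $Y\in\ker\beta$ acts by $\lambda(Y)-\frac12\alpha(Y)$. By \eqref{eq-shift}, $F[x]/(x^p)$ is a quotient of $\ind_{\h'}^\fk F_{\lambda'}$.
\end{proof}

\subsection{Existence of parameters}

\begin{Def}\label{def-par}
A form $f\in\gs$ is a {\it parameter} of a primitive ideal $P$ if the following two conditions hold.
\begin{itemize}
\item $I(f)\subset P$.
\item For every invariant closed set $Z$ not containing $f$, and for almost all reductions, some simple $\g_F$-module killed by $P_F$ does not lie over $Z$.
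\end{itemize}
\end{Def}

\begin{Prop}\label{prop-steps}
\begin{enumerate}[(a)]
\item In the setting of \S\ref{ssec-ab}, let $f$ extend $\ell$. If $\bar f$ is a parameter of $\bar P$, then $f$ is a parameter of $\ind\bar P$.
\item In the setting of \S\ref{ssec-heis}, let $f$ extend $\ell$. If $f_1$ is a parameter of $P_1$, then $f$ is a parameter of $\cW\otimes P_1$.
\item If $\g$ is reductive and $f$ is regular, then $f$ is a parameter of every primitive ideal with infinitesimal character $\chi(f)$.
\end{enumerate}
\end{Prop}
\begin{proof}
Call $P$ the ideal of $U(\g)$ under consideration. The inclusion $I(f)\subset P$ follows from Proposition \ref{prop-cont} and Example \ref{exa-red}. Let $Z\not\ni f$ be an invariant closed set. All that follows is meant for almost all reductions.

\medskip

(a) Let $\bar Z$ be the set of forms on $\bar\g$ whose pull-back to $\g_1$ has all its extensions to $\g$ in $Z$. It is closed, invariant, and does not contain $\bar f$. Choose a simple module $\bar L$, killed by $\bar P_F$, that does not lie over $\bar Z$. Since $I(\bar f)\subset\bar P$, the ideal $\fa_F$ acts on $\bar L$ by $\ell$.

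Let $L$ be a simple quotient of $\ind\bar L$. The ideal $P$ lies in the left ideal generated by the twist of $\bar P$, and this inclusion persists over $F$. So $P_F$ kills the generating subspace of $\ind\bar L$, and hence kills $L$. For the same reason $L$ is killed by the central elements $(X-\ell(X))^p$, $X\in\fa_F$.

Suppose that $L$ lies over $Z$. By Lemma \ref{lem-movep} and \eqref{eq-ab}, it is a subquotient of $\ind M(\bar\h,\bar\lambda)$, for an adapted pair with $\lambda+\h^\perp\subset Z_F$. By transfer $\bar\lambda+\bar\h^\perp\subset\bar Z_F$. The twist of $\bar L$ by $\theta_{\g/\g_1}$ embeds into $L$, so Lemma \ref{lem-filt}(ii) shows that $\bar L$ is a subquotient of $M(\bar\h,\bar\lambda)$. This contradicts the choice of $\bar L$.

\medskip

(b) Let $Z_1$ be the set of restrictions to $\g_1$ of those elements of $Z$ that extend $\ell$. It is closed, invariant, and does not contain $f_1$. Choose a simple module $L_1$, killed by $(P_1)_F$, that does not lie over $Z_1$.

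The quotient of $\cW_F$ by the central elements $X^p$, $X\in N_F$, is a matrix algebra. Its simple module $\Phi$ has dimension $p^{\dim N/2}$. Through \eqref{eq-weyl}, $L=\Phi\otimes L_1$ is a simple $\g_F$-module. It is killed by $P_F$ and by $(X-\ell(X))^p$ for $X\in\fn_F$.

Suppose that $L$ is a subquotient of $M(\h,\lambda)$ with $\lambda+\h^\perp\subset Z_F$. By transfer, $\h$ normalizes some $\fa=Fz\oplus N'$ with $N'$ Lagrangian. By Lemma \ref{lem-movep} we may assume that the pair is adapted. Then $\lambda_{|\h_1}+\h_1^\perp\subset(Z_1)_F$. Dividing \eqref{eq-heis} by the $X^p$, $X\in N_F$, we find that $\Phi\otimes L_1$ is a subquotient of $\Phi\otimes M(\h_1,\lambda_{|\h_1})$. Hence $L_1$ is a subquotient of $M(\h_1,\lambda_{|\h_1})$, a contradiction.

\medskip

(c) The set $T=\{\nu\in\ft^*\,|\,\nu+\fb^\perp\subset Z\}$ is closed. We have $\chi(f)\notin\chi(T)$, since otherwise $Z$ would contain a conjugate of $f$ by Example \ref{exa-red}. Choose a central $\zeta\in U(\g)$ such that $\gamma(\zeta)$ vanishes on $T$ and takes the value $1$ at $\chi(f)$. Then $\zeta-1\in P$.

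Let $(\h,\lambda)$ be a complex pair with $\lambda+\h^\perp\subset Z$. After conjugation $\h\subset\fb$, and then every extension to $\g$ of an element of $Z_\fb$ lies in $Z$. So the space $A$ of Lemma \ref{lem-red} lies in $T$, and $\zeta\cdot1=0$ in $M(\h,\lambda)$. By transfer the same is true for pairs of $\g_F$. Hence $\zeta$ kills every simple module that lies over $Z$.

On the other hand, $U(\g_F)/P_F\neq0$ by generic freeness, and $\zeta$ acts by $1$ on its simple modules.
\end{proof}

\begin{Cor}\label{cor-exist}
Every primitive ideal has a parameter, and every $f\in\gs$ is a parameter of $I(f)$.
\end{Cor}
\begin{proof}
We use induction on $\dim\g$ and Lemma \ref{lem-cases}. The reductive case is Proposition \ref{prop-steps}(c).

Otherwise, by Lemma \ref{lem-mackey} or \eqref{eq-weyl}, a primitive ideal has the form $\ind\bar P$ or $\cW\otimes P_1$ for a smaller Lie algebra. A parameter of $\bar P$, respectively $P_1$, agrees with $\ell$ on the central image of $\fa$, respectively on $z$. It thus comes from a form on $\g$ extending $\ell$, and Proposition \ref{prop-steps} applies.

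The second claim follows in the same way from the last assertions of Proposition \ref{prop-cont}.
\end{proof}

\subsection{Simple modules of a family}

For an invariant closed set $Z$, let $\Omega_Z$ be the set of all pairs with $\lambda+\h^\perp\subset Z$. It is closed and $G$-stable.

\begin{Prop}\label{prop-proper}
For almost all reductions, every simple $\g_F$-module killed by $J(\Omega_Z)_F$ lies over $Z$.
\end{Prop}
\begin{proof}
Give $\Omega_Z$ its reduced structure, and choose a model $\Omega_\Lambda$ that is closed in the dual tautological bundle over $\Gr_\Lambda$. We may assume that its $F$-points are pairs of $\g_F$ with $\lambda+\h^\perp\subset Z_F$.

Let $\cM$ be the quotient of $\mathcal O_{\Omega_\Lambda}\otimes U(\g_\Lambda)$ by the left ideal generated by the elements
$$
X-\lambda(X)-\theta_{\g/\h}(X)\,,
$$
where $X$ is a local section of the tautological bundle. The fibres of $\cM$ are the modules $M(\h,\lambda)$. Let $O_i$ be the coordinate rings of the standard charts of $\Gr_\Lambda$. Let $R_i$ be the coordinate ring of the part of $\Omega_\Lambda$ above the $i$-th chart, and $\cM_i$ the module of sections of $\cM$ on that part.

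\medskip

\noindent{\it Step 1: the annihilator of the family commutes with reduction.} Consider
$$
\varphi:U(\g_\Lambda)\longrightarrow\bigoplus_i\cM_i\,,\qquad u\longmapsto(u\cdot1)_i\,.
$$
Over $\C$, each $\cM_i$ is free over the reduced ring $R_i\otimes\C$. So the kernel of $\varphi_\C$ is $J(\Omega_Z)$, by Lemma \ref{lem-closure}.

By Lemma \ref{lem-free} we may assume that the cokernel of $\varphi$ is $\Lambda$-free. Then $\ker\varphi_F$ is spanned by the image of $\ker\varphi$. The latter is a finitely generated left ideal contained in $J(\Omega_Z)$. Hence, for almost all reductions,
\begin{equation}\label{eq-ker}
\ker\varphi_F\subset J(\Omega_Z)_F\,.
\end{equation}

\noindent{\it Step 2: the family is coherent over the Grassmannian.} Let $X_1,\dots,X_d$ be a frame of the tautological bundle on the $i$-th chart. The $O_i$-algebra $R_i$ is generated by the functions $\lambda(X_k)$, and
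$$
\lambda(X_k)\cdot1=\big(X_k-\theta_{\g/\h}(X_k)\big)\cdot1\,,
$$
where $\theta_{\g/\h}(X_k)$ is given by an element of $O_i$. It follows that $\cM_i$ is generated by $1$ over $O_i\otimes U(\g_\Lambda)$. In particular $\cM_{i,F}$ is finitely generated over $O_{i,F}\otimes\cZ$.

\medskip

\noindent{\it Step 3: a properness argument.} Let $L$ be a simple module killed by $J(\Omega_Z)_F$, and let $\fc$ be its annihilator in $\cZ$. The algebra $U(\g_F)/\fc U(\g_F)$ is finite dimensional. We can therefore choose $u\in U(\g_F)$ that acts by $1$ on $L$ and by $0$ on all other simple modules killed by $\fc$.

The algebra $C=\cZ[u]$ is commutative and finitely generated. The annihilator of $L$ in $C$ is the maximal ideal $\mathfrak d=(\fc,u-1)$. By Step 2, the modules $\cM_{i,F}$ glue to a coherent sheaf on $\Gr_F\times\Spec C$. Let $E\subset\Spec C$ be the projection of its support. Since $\Gr_F$ is projective, $E$ is closed. It is thus the zero set of $\bigcap_i\Ann_C\cM_{i,F}$. By \eqref{eq-ker} this ideal kills $L$, so $\mathfrak d\in E$.

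Consequently, for some $i$, the fibre of $\cM_{i,F}$ at some closed point of $\Gr_F\times\{\mathfrak d\}$ is non-zero. This fibre is a finite dimensional $R_{i,F}$-module. It therefore has a non-zero fibre at a closed point $(\h,\lambda)$ of $\Spec R_{i,F}$. In other words,
$$
M/\mathfrak dM\neq0\qquad\textrm{for}\quad M=M(\h,\lambda)\,.
$$
So $u-1$ is not invertible on the finite dimensional module $M/\fc M$. By the choice of $u$, one of the composition factors of $M/\fc M$ is $L$.
\end{proof}


\section{Bicontinuity}

\subsection{The infinitesimal character}

\begin{Thm}\label{thm-main}
There is a unique map $\pi:\Prim U(\g)\to\gs/G$ such that, for every set of pairs $\Omega$ and every primitive ideal $P$,
\begin{equation}\label{eq-main}
J(\Omega)\subset P\quad\Longleftrightarrow\quad\pi(P)\subset Z(\Omega)\,.
\end{equation}
It satisfies $\pi(I(f))=G\cdot f$ and $I(\pi(P))\subset P$, and its fibres are finite.
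\end{Thm}
\begin{proof}
Let $f$ be a parameter of $P$, which exists by Corollary \ref{cor-exist}. If $f\in Z(\Omega)$, then $J(\Omega)\subset I(f)\subset P$ by Proposition \ref{prop-cont}.

Conversely, assume that $J(\Omega)\subset P$ and put $Z=Z(\Omega)$. Then $\Omega\subset\Omega_Z$, so $J(\Omega_Z)\subset P$. By Proposition \ref{prop-proper}, for almost all reductions every simple module killed by $P_F$ lies over $Z$. Definition \ref{def-par} forces $f\in Z$. Thus the orbit $G\cdot f$ satisfies \eqref{eq-main}.

Suppose that two orbits in $\gs$ satisfy \eqref{eq-main}. Take for $\Omega$ a solvable polarization of a point of either one. By \eqref{eq-pol} each orbit lies in the closure of the other, so they coincide. This defines $\pi$, proves its uniqueness, and shows that all parameters of $P$ are conjugate. Conjugates of parameters are clearly parameters. The two displayed properties of $\pi$ follow from Corollary \ref{cor-exist} and Definition \ref{def-par}.

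We prove by induction that finitely many $P$ have a given parameter $f$. For reductive $\g$ this is in Example \ref{exa-red}. Otherwise write $P=\ind\bar P$ or $P=\cW\otimes P_1$ as in the proof of Corollary \ref{cor-exist}. A parameter of $\bar P$ or $P_1$ extends to a parameter $f'$ of $P$, so $f=g\cdot f'$ for some $g\in G$. The automorphism $g$ preserves $P$ and the ideals of $\g$. Transporting the whole decomposition by $g$, we may assume that $f'=f$. Then $\ell$ is the restriction of $f$, and $\bar P$ or $P_1$ has parameter $\bar f$ or $f_1$. This leaves finitely many possibilities.
\end{proof}

\begin{proof}[Proof of the Theorem of the Introduction]
Choose a solvable polarization for each $f\in\Sigma$. By \eqref{eq-pol}, the equivalence \eqref{eq-main} becomes the one stated in the Introduction. It says that the preimage under $\pi$ of a closed set is closed, so $\pi$ is continuous.

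Let $K\subset U(\g)$ be an ideal and let $\Sigma=\{f\in\gs\,|\,K\subset I(f)\}$. By Proposition \ref{prop-cont}(ii), $\Sigma$ is closed in $\gs$. So $I$ is continuous. Since $\pi\circ I$ is the identity, $I$ is a homeomorphism onto its image.
\end{proof}

\begin{Rem}
If $\g$ is solvable, the induction ends with an abelian Lie algebra, and one gets $P=I(\pi(P))$ for every $P$. Thus $\pi$ is the inverse of the Dixmier map, and we recover the theorem of \cite{Ma}. If $\g$ is reductive, $\pi$ is the usual infinitesimal character. Theorem \ref{thm-main} does not describe the inclusions inside a fibre of $\pi$.
\end{Rem}

\begin{Rem}
The restriction to $\gs$ is necessary. For $\mathfrak{sl}_2$ the zero orbit lies in the closure of the regular nilpotent orbit, whose ideal is maximal and of infinite codimension. So no continuous extension of $I$ sends $0$ to the augmentation ideal. The parameter of the augmentation ideal is $\rho$, in agreement with the shift in the trace formula of \cite{CN}.
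\end{Rem}

\subsection{Induction, restriction and tensor products}

We first observe that the annihilator of a family of induced modules depends only on its classical support.

\begin{Cor}
For every set of pairs $\Omega$ one has $J(\Omega)=\bigcap_{f\in Z(\Omega)\cap\gs}I(f)$.
\end{Cor}
\begin{proof}
An ideal induced from a character is completely prime \cite{Co74}. So $J(\Omega)$ is the intersection of the primitive ideals $P$ that contain it. By Theorem \ref{thm-main}, such a $P$ satisfies $\pi(P)\subset Z(\Omega)$ and $I(\pi(P))\subset P$. This gives one inclusion, and Proposition \ref{prop-cont}(ii) gives the other.
\end{proof}

Let $\fk\subset\g$ be a subalgebra, with algebraic adjoint group $K$, and let $\pr:\g^*\to\fk^*$ be the restriction map.

\begin{Thm}\label{thm-funct}
Let $P\in\Prim U(\g)$ and $Q\in\Prim U(\fk)$. Let $f,f'\in\gs$, and let $\eta\in\fk^*$ have a solvable polarization.
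\begin{enumerate}[(i)]
\item $\ind_\fk^\g I(\eta)\subset P$ if and only if $\pi(P)\subset\overline{G\cdot\pr^{-1}(K\cdot\eta)}$.
\item $I(f)\cap U(\fk)\subset Q$ if and only if $\pi(Q)\subset\overline{\pr(G\cdot f)}$.
\item Let $V$ and $V'$ be modules with annihilators $I(f)$ and $I(f')$. Then $\Ann(V\otimes V')\subset P$ if and only if $\pi(P)\subset\overline{G\cdot f+G\cdot f'}$.
\end{enumerate}
\end{Thm}
\begin{proof}
(i) Let $\fp\subset\fk$ be a solvable polarization of $\eta$. Then $\ind_\fk^\g I(\eta)=J(\fp,\eta)$. By \eqref{eq-pol} for $\fk$, the set $Z(\fp,\eta)\subset\g^*$ is the stated closure. Now apply \eqref{eq-main}.

(ii) Let $\fp$ be a solvable polarization of $f$. Let $G'\subset G$ be the dense open set of those $g$ for which $\fk\cap g\fp$ has minimal dimension. Fix $g\in G'$ and $X\in\fk\cap g\fp$. For $Y\in\g$, extend $X$ to a holomorphic family $X_t\in\fk\cap\exp(t\ad Y)g\fp$. Differentiating at $t=0$ gives $[Y,X]\in\fk+g\fp$. Hence $X$ acts trivially on $\g/(\fk+g\fp)$, and
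$$
\theta_{\g/g\fp}(X)=\theta_{\fk/\fk\cap g\fp}(X)\,.
$$
By the PBW theorem, the $\fk$-submodule of $M(g\fp,gf)$ generated by $1$ is therefore the module of the pair $(\fk\cap g\fp,gf)$ of $\fk$. Let $\Omega$ be the set of these pairs, for $g\in G'$.

By Lemma \ref{lem-closure} and the density of $G'$, the ideal $I(f)\cap U(\fk)$ consists of the elements of $U(\fk)$ that kill all these generators. So it equals $J(\Omega)$. The union of the affine spaces of $\Omega$ is $\pr\big(G'\cdot(f+\fp^\perp)\big)$, so $Z(\Omega)=\overline{\pr(G\cdot f)}$ by \eqref{eq-pol}. We conclude with \eqref{eq-main} for $\fk$.

(iii) The annihilator of $V\otimes V'$ in $U(\g\oplus\g)$ is $I(f,f')$. Apply (ii) to the diagonal subalgebra.
\end{proof}

Since $I(\pi(P))\subset P$, part (ii) gives a branching constraint for all simple modules.

\begin{Cor}
Let $V$ be a simple $\g$-module and $V'$ a simple $\fk$-module which is a subquotient of $V$. Then $\pi(\Ann V')\subset\overline{\pr\big(\pi(\Ann V)\big)}$.
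\end{Cor}

\end{document}
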